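\documentclass[10pt]{article}
\usepackage[a4paper,total={6.8in,9.9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newcommand{\bl}[1]{\langle #1\rangle}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\net}{\mathcal{N}}

\title{Weighted Intersection of Sparsity Matroids\\in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(k,\ell)$-sparse edge sets of a vertex-weighted hypergraph form a \emph{count matroid}. Examples include the graphic and transversal matroids, the planar rigidity matroid, and the matroids of scene analysis and of rooted vertex-connectivity.

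We give a randomized algorithm that finds a maximum-weight common independent set of any two count matroids in $m^{1+o(1)}$ time, where $m$ is the input size. The weights are polynomially bounded integers, the edges may have any size, and $\ell$ may be any constant, or even as large as $m^{o(1)}$. In particular, the usual restriction $\ell<2k$ is not needed. In this generality, the known algorithms take quadratic time even for a single matroid.

It follows that a minimum-cost rooted $\kappa$-vertex-connected spanning subgraph of a digraph can be found in almost-linear time for every fixed $\kappa$, improving Gabow's $O(\kappa^2n^2m)$ bound for this problem of Frank and Tardos. Minimum-cost packings of rigid spanning subgraphs can be found within the same time.
\end{abstract}

\section{Introduction}

Let $H=(V,E)$ be a hypergraph, possibly with parallel edges, let $k:V\to\Z_{>0}$, and let $\ell\geq0$ be an integer. The \emph{size} of $H$ is $\sum_{e\in E}|e|$. For $F\subseteq E$, we write $V(F)$ for the union of the edges in $F$. A set $I\subseteq E$ is \emph{$(k,\ell)$-sparse} if
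\[
|F|\leq k(V(F))-\ell\qquad\text{for every nonempty }F\subseteq I.
\]
The sparse sets are the independent sets of a matroid, called a \emph{count matroid} or sparsity matroid~\cite{lorea,frankbook}.

\smallskip
For graphs with constant $k$ and $\ell<2k$, these are the classical sparsity matroids. They include the union of $k$ graphic matroids ($\ell=k$) and the planar rigidity matroid ($k=2$, $\ell=3$)~\cite{laman}. Many applications need the general definition. Whiteley's matroid for scene analysis has vertex weights $1$ and $3$ and $\ell=3$~\cite{whiteley}. Body--rod--bar frameworks in space lead to weights $5$ and $6$ and $\ell=6$~\cite{tanigawa}. Rooted $\kappa$-vertex-connectivity is described by edges of size three, with $\ell=\kappa$ and with vertices of weight one~\cite{frank2009}. The case $\ell=0$ contains the partition and transversal matroids.

\smallskip
We study the \emph{weighted intersection problem}. Two hypergraphs, each with its own $k$ and $\ell$, have their edges indexed by the same set $E$. Given $w\in\Z^E$, we seek a set of maximum weight that is sparse in both. Recognizing sparsity, computing the rank, finding an optimal basis, and packing bases are all special cases. We assume that $k$ and $|w|$ are bounded by a polynomial in the input size. A bound $m^{1+o(1)}$ means $O(m^{1+\varepsilon})$ for every fixed $\varepsilon>0$.

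\subsection{Earlier algorithms}

\paragraph{One matroid.}
Pebble games~\cite{leestreinu,streinutheran} insert edges one at a time along augmenting paths, and take at least quadratic time in the worst case. For graphs with $\ell<2k$, De\'ak and Madarasi find a maximum-weight sparse subgraph in $O(n^2+m)$ time~\cite{dmweighted}. Arkhipov and Kolmogorov~\cite{ak} compute the rank in almost-linear time when $\ell=k$, improving on Gabow and Westermann~\cite{gw}. Our starting point is the almost-linear recognition algorithm of De\'ak and Madarasi for graphs with $\ell<2k$~\cite{dm}. It reduces sparsity to rooted arc-connectivity and applies centroid decomposition to forests in which the relevant sets are connected. The argument that supplies these forests does not extend beyond $\ell=2k$.

\paragraph{Two matroids.}
Weighted matroid intersection is solvable in polynomial time~\cite{edmonds,frank1981}, and Gabow and Xu~\cite{gabowxu} solve it for two graphic matroids in $\widetilde O(m\sqrt n)$ time. We know of no published subquadratic algorithm for general count matroids, or even for the rigidity matroid and a partition matroid.

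\paragraph{Rooted connectivity.}
Frank and Tardos~\cite{ft} used submodular flows to find a minimum-cost subgraph with $\kappa$ internally disjoint paths from a root to every other vertex. Gabow~\cite{gabow1993} obtained the bound $O(\kappa^2n^2m)$, and Frank~\cite{frank2009} later reduced the problem to matroid intersection. It is a standard subroutine in approximation algorithms for vertex-connectivity network design~\cite{kr}. For the \emph{arc}-disjoint version, Zhou~\cite{zhou} recently obtained $\widetilde O(\kappa m+\kappa^4n)$ time.

\subsection{Our contribution}

Our main result, Theorem~\ref{thm:main}, solves the weighted intersection problem with high probability in expected time $m^{1+o(1)}$ whenever $\ell\leq m^{o(1)}$. The proof has three parts.

First, we construct a flow network that approximates a count matroid around a given independent set (Section~\ref{sec:blocks}). This uses a centroid decomposition in the spirit of~\cite{dm}, which we obtain without any forest, from a Helly property of the tight sets. To compute the maximal tight sets, we combine local path reversal~\cite{chechik,forster} with a sampling hierarchy like that of Thorup and Zwick~\cite{tz}.

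Second, we round a fractional sparse vector to an integral one while preserving its expectation exactly (Section~\ref{sec:round}). Randomized pipage rounding~\cite{as,ccpv} does this two coordinates at a time. We show that either many coordinates can be rounded at once, or a few much smaller rounding problems create a tight set along which the instance splits.

Third, we keep one independent set in each matroid, optimize over the two networks by a minimum-cost flow, move both sets slightly toward the result, and round (Section~\ref{sec:main}). Repeatedly resampling a tree through a flow network built around it is the idea behind the directed minimum-cut algorithm of Fleischmann, Li, Saranurak and Wang~\cite{flsw}; see also~\cite{cs}. We run two such processes together and prove their convergence by weight splitting.

\paragraph{Summary of running times.}
Table~\ref{tab} lists the main consequences. Our algorithms are randomized and rely on almost-linear minimum-cost flow, so they are not purely combinatorial.

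\begin{table}[ht]
\centering
\caption{Running times for fixed $\ell$ and $\kappa$, where $m$ is the input size.}\label{tab}
\begin{tabular}{@{}lll@{}}
\toprule
Problem & Old bounds & New bounds\\
\midrule
Maximum-weight sparse set in a hypergraph & $O(m^2)$~\cite{streinutheran} & $m^{1+o(1)}$\\
Weighted intersection of two count matroids & polynomial~\cite{edmonds,frank1981} & $m^{1+o(1)}$\\
Cheapest $\kappa$ edge-disjoint rigid spanning subgraphs & polynomial~\cite{edmonds,frank1981} & $m^{1+o(1)}$\\
Cheapest rooted $\kappa$-vertex-connected subgraph & $O(n^2m)$~\cite{gabow1993} & $m^{1+o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Algorithmic and structural preliminaries}

\subsection{Conventions and primitives}

Let $N$ be the total size of the two input hypergraphs. We fix a small constant $\varepsilon>0$, assume that $N$ is large, and put
\[
L=\lceil N^{\varepsilon}\rceil,\qquad M=L^2 .
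\]
Every hypergraph that arises has size $O(N)$ and weights polynomial in $N$. A procedure on a hypergraph of size $m$ is \emph{fast} if its expected running time is $m\cdot N^{O(\sqrt\varepsilon)}$, with an absolute constant in the exponent. Thus $L^{O(1)}$ fast calls together are fast. Logarithms are binary. We use two subroutines as black boxes.

\paragraph{Subroutine 1. \textnormal{\textsc{MinCostFlow}}.}
\emph{Input:} a network with $m$ arcs and polynomially bounded integer capacities, costs and demands. \emph{Output:} an integral minimum-cost flow; as a special case, a maximum flow and a minimum cut. \emph{Implementation:} this takes $m^{1+o(1)}$ time~\cite{brand}. The endpoints of a path decomposition can be found in $O(m\log m)$ further time~\cite{st}. Infinite capacities stand for large polynomial ones.

\paragraph{Subroutine 2. \textnormal{\textsc{CutPlayer}}.}
\emph{Input:} a set $R$ of even size. \emph{Output:} in each of $J=O(\log^2|R|)$ rounds, a bisection of $R$, which an adaptive opponent answers with a perfect matching across it. With high probability, every $S\subseteq R$ with $|S|\leq|R|/2$ is left by at least $|S|/2$ matching edges in total. \emph{Implementation:} the strategy of Khandekar, Rao and Vazirani~\cite{krv} takes $\widetilde O(|R|)$ time.

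\medskip
We also use the following standard results.
\begin{enumerate}[label=(F\arabic*),itemsep=1pt]
\item\label{f:matroid} Let $g$ be a positive, nondecreasing integer function on the nonempty subsets of a set, submodular on intersecting pairs. The sets $I$ with $|A|\leq g(A)$ for all nonempty $A\subseteq I$ form a matroid. The rank of $A$ is the minimum of $|A\setminus\bigcup_i A_i|+\sum_i g(A_i)$ over families of disjoint nonempty sets $A_i\subseteq A$~\cite{edmonds,frankbook}.
\item\label{f:split} If $I$ is a common independent set of two matroids of maximum $w$-weight, then $w=w_1+w_2$, where $I$ is an independent set of maximum $w_i$-weight in the $i$th matroid~\cite{frank1981}.
\item\label{f:iso} If independent uniform elements of $\{1,\dots,\Theta\}$ are added to fixed weights on $E$, then a given nonempty family of subsets of $E$ has a unique heaviest member with probability at least $1-|E|/\Theta$~\cite{mvv}.
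\item\label{f:mix} Suppose that a digraph on $R$ has all indegrees and outdegrees equal to $J$, and that at least $|S|/4$ arcs leave every set $S$ with $|S|\leq|R|/2$. Then after some $\tau=O(J^2\log|R|)$ steps, all transition probabilities of the lazy random walk are at least $0.9/|R|$~\cite{mihail}.
\end{enumerate}

\subsection{Blocks and orientations}

An edge with $k(e)\leq\ell$ lies in no sparse set, so we assume $k(e)>\ell$ for all $e$. We also assume $V=V(E)$.

\begin{definition}
For $x\in\mathbb{R}^E_{\geq0}$, the \emph{slack} of $F\subseteq E$ is
\[
s(F)=k(V(F))-\ell-x(F).
\]
The vector $x$ is \emph{$(k,\ell)$-sparse} if $s(F)\geq0$ for all nonempty $F$. A \emph{block} is a nonempty set of slack zero, and a \emph{component} is a maximal block. A sparse vector is \emph{tight} if $E$ is a block.
\end{definition}

\begin{note}\label{note:wlog}
Adding a new vertex of weight $j$ to every edge and raising $\ell$ by $j$ changes the slack of no nonempty set. Hence we may assume $\ell\geq1$. A sparse vector becomes tight if we add a \emph{dummy edge} equal to $V$, with value $s(E)$. The blocks that avoid the dummy edge are exactly the original blocks.
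\end{note}

\begin{lemma}\label{lem:uncross}
The function $s$ is submodular. Statements (i)--(iii) hold for sparse $x$, and (iv) holds for every $x$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If two blocks $F,F'$ intersect, then $F\cap F'$ and $F\cup F'$ are blocks, and $V(F\cap F')=V(F)\cap V(F')$.
\item If two blocks $F,F'$ are disjoint, then $s(F\cup F')=\ell-k(V(F)\cap V(F'))$.
\item If blocks $F_1,\dots,F_q$ intersect pairwise, then $k(\bigcap_iV(F_i))-x(\bigcap_iF_i)=\ell$.
\item If $W_1,\dots,W_q$ are disjoint blocks, then $s(F)\geq\sum_is(F\cap W_i)+s(F\cup\bigcup_iW_i)$ for every $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Submodularity, (i) and (ii) follow from $s(\emptyset)=-\ell$, the positivity of $k$, and the identity
\[
s(F)+s(F')-s(F\cap F')-s(F\cup F')=k(V(F)\cap V(F'))-k(V(F\cap F')).
\]
In (iii), the union of every nonempty subfamily is a block. By inclusion--exclusion, the left-hand side therefore equals $\sum_{\emptyset\neq I\subseteq[q]}(-1)^{|I|+1}\ell=\ell$. For (iv), add the sets $W_i$ to $F$ one by one and use submodularity.
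\end{proof}

In particular, the components are disjoint. If $x$ is tight, there is a smallest block $\bl e$ containing a given edge $e$, and a smallest block $\bl{e,f}$ containing two given edges. Edges $e$ and $f$ belong to the same \emph{class} if $\bl e=\bl f$, that is, if no block separates them.

Let $x$ be integral. An \emph{orientation} of $x$ consists of integers $a(v,e)\geq0$, for $v\in e$, with $\sum_va(v,e)=x(e)$ and $\sum_ea(v,e)\leq k(v)$. By Hall's theorem, one exists exactly when $x$ is $(k,0)$-sparse, and one maximum flow finds it. Its \emph{digraph} $D$ has node set $E\cup V\cup\{o\}$ and the following arcs:
\[
v\to e\ \text{ of capacity }\infty,\qquad e\to v\ \text{ of capacity }a(v,e),\qquad o\to v\ \text{ of capacity }k(v)-\textstyle\sum_ea(v,e),
\]
where $v\in e$ in the first two cases. Arcs of capacity zero are omitted. Write $\varrho(X)$ for the capacity entering a set $X\subseteq E\cup V$, and let $F=X\cap E$. Then $\varrho(X)$ is finite exactly when $V(F)\subseteq X$, and in that case
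\begin{equation}\label{eq:cut}
\varrho(X)=k(X\cap V)-x(F)\geq s(F)+\ell,\qquad\text{with equality exactly for }X=\widehat F:=F\cup V(F).
\end{equation}
This is the hypergraph form of the correspondence between sparsity and rooted connectivity used in~\cite{dm}.

The \emph{base} $b_F$ of a block $F$ records where the capacity enters $\widehat F$. That is, $b_F(v)=k(v)-\sum_{e\in F}a(v,e)$ for $v\in V(F)$, and $b_F(v)=0$ otherwise. Note that $b_F(V)=\ell$.

\section{Representing the blocks}\label{sec:blocks}

In this section, $x$ is integral and sparse, and $1\leq\ell\leq L^{O(1)}$.

\subsection{Finding the components}

Fix an orientation. For each edge, we will compute a short list that contains the base of its component, if it has one. The lists are built by the following local procedure. Some edges are \emph{marked}, and a \emph{stop node} is a marked edge or the node $o$. Every search scans arcs one at a time and halts as soon as it discovers a stop node.

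\begin{algorithm}[H]
\caption{\textsc{Probe}$(c)$, for an edge $c$}
\begin{algorithmic}[1]
\State If $c$ is marked, report $c$ and stop.
\State Repeat $\ell$ times: search backward from $c$ in the residual digraph, and push one unit of flow to $c$ from the stop node found.
\State Decompose the flow into $\ell$ paths and some cycles.
\For{each path, with nodes $c=u_0,u_1,\dots$ listed backward}
\State By one continuing backward search, compute $Z_0\subseteq Z_1\subseteq\cdots$, where $Z_i$ is the set of nodes that reach $u_i$ in the residual digraph.
\EndFor
\State Let $Z$ be the union, over all paths, of the sets $Z_i$ completed before the search halted.
\State Report the marked edges discovered and, if $Z\neq\emptyset$, the base of $Z\cap E$. Undo the flow.
\end{algorithmic}
\end{algorithm}

The searches in line~2 succeed by~\eqref{eq:cut}. If $Z\neq\emptyset$, then $Z$ contains $c$, contains no stop node, and has no entering residual arc. Hence $\varrho(Z)=\ell$, so $Z=\widehat F$ for a block $F$. At most $2\ell$ edges are reported.

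\begin{lemma}\label{lem:probe}
If $c$ lies in a component $K$, then \textsc{Probe}$(c)$ reports $b_K$ or a marked edge of $K$.
\end{lemma}

\begin{proof}
Suppose that no edge of $K$ is reported. Then all $\ell$ units of flow start outside $\widehat K$. Since $\varrho(\widehat K)=\ell$, they saturate the arcs entering $\widehat K$, and no flow leaves $\widehat K$. So no residual arc enters $\widehat K$, and each path meets $\widehat K$ in a segment $u_0,\dots,u_i$. The corresponding set $Z_i$ lies in $\widehat K$. It is completed, because a stop node in it would be a marked edge of $K$, and the search would report one.

Thus $Z$ contains the head of every arc entering $\widehat K$. The block $Z\cap E$ contains $c$, so $Z\subseteq\widehat K$. Every arc entering $\widehat K$ therefore enters $Z$. Both sets have entering capacity $\ell$, so their bases agree.
\end{proof}

\begin{proposition}\label{prop:comp}
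There is a fast procedure that finds all components. There is also a fast procedure that decides whether a given integral vector is sparse.
\end{proposition}

\begin{proof}
Let $d=\lceil\varepsilon^{-1/2}\rceil$ and $\pi_j=m^{-j/d}$. For $0\leq j<d$, let $E_j$ contain each edge $e$ independently with probability $\min\{1,\pi_j|e|\}$. Thus $E_0=E$. Put $E_d=\emptyset$. For $j=d-1,\dots,0$ and each $c\in E_j$, run \textsc{Probe}$(c)$ with $E_{j+1}$ marked. The level-$j$ list of $c$ consists of the reported base and the level-$(j+1)$ lists of the reported edges. Lists have at most $(2\ell+1)^d$ entries. By Lemma~\ref{lem:probe} and induction, every list of an edge in a component $K$ contains $b_K$.

Identify equal bases by sorting. For each base $b$, let $F$ be the set of edges whose level-$0$ list contains $b$. While some $v\in V(F)$ has $k(v)-\sum_{e\in F}a(v,e)>b(v)$, delete from $F$ all edges containing $v$. This takes time linear in the initial size of $F$. The final set has $s(F)+\ell\leq b(V)=\ell$, so it is empty or a block. If $b=b_K$, then no edge of $K$ is ever deleted. Merging the intersecting blocks found therefore gives the components.

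To bound the cost of a probe at level $j<d-1$, reveal each mark when its edge is first discovered. For every edge $e$, we have $|e|\Pr[e\text{ is unmarked}]\leq\Pr[e\text{ is marked}]/\pi_{j+1}$. At most $2\ell$ marked edges are discovered, so the discovered unmarked edges have expected total size at most $2\ell/\pi_{j+1}$. Each of the $2\ell$ searches takes time linear in this total plus $\ell$. A probe thus takes expected time $O(\ell^2/\pi_{j+1})$. The same bound is trivial for $j=d-1$. Since $\Ex|E_j|\leq\pi_jm$, the total time is $\widetilde O((2\ell+1)^{d+2}m^{1+1/d})=m\cdot N^{O(\sqrt\varepsilon)}$.

To test sparsity, first look for an orientation. Then check, for $i=0,\dots,\ell-1$, that there is no block for the parameters $(k,i)$. For $i=0$, use Note~\ref{note:wlog}.
\end{proof}

\subsection{A centroid decomposition without a tree}

A \emph{pin} is an integer vector $p$ with $0\leq p\leq k$ and $p(V)=\ell$. A block $F$ \emph{covers} a vertex set $S$ if $S\subseteq V(F)$, and it covers a pin if it covers its support.

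\begin{lemma}\label{lem:centroid}
Given a block $W$, a fast procedure on $W$ finds a pin $p$ covered by $W$ and disjoint blocks $W_1,\dots,W_q\subseteq W$ with the following properties. Every block contained in $W$ covers $p$ or lies in some $W_i$. Each $W_i$ has at most $1-1/(16\ell)$ times the size of $W$.
\end{lemma}

\begin{proof}
We work inside $W$. There are two ways to obtain the first property.
\begin{itemize}[itemsep=1pt]
\item For an edge $c$, take any pin supported in $c$, together with the components of $W\setminus\{c\}$.
\item For a pin with support $S$, take the \emph{clusters} of $S$. These are obtained from the blocks not covering $S$ by repeatedly merging intersecting sets. To compute them, find for each $v\in S$ the components of the edges avoiding $v$, and merge.
\end{itemize}
Let $\mu$ be the distribution on $W$ with $\mu(e)$ proportional to $|e|$. Call a block $F$ \emph{heavy} if $\mu(F)>1/2$. The heavy blocks intersect pairwise.

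\smallskip\noindent\emph{Existence.}
If the heavy blocks have a common edge $c$, then no component of $W\setminus\{c\}$ is heavy. Otherwise, let $S$ be the set of vertices covered by all heavy blocks. Then $k(S)=\ell$ by Lemma~\ref{lem:uncross}(iii). We claim that no cluster of $S$ is heavy.

Call the minimal blocks covering $S$ \emph{atoms}. They are disjoint by Lemma~\ref{lem:uncross}(i). Suppose that a cluster $C$ is heavy. For each heavy $F$, the block $C\cap F$ covers $S$ and so contains an atom. The heavy blocks have no common edge, so $C$ contains two distinct atoms $A$ and $A'$. By Lemma~\ref{lem:uncross}(ii), $V(A)\cap V(A')=S$ and $A\cup A'$ is a block.

Take a shortest sequence $F_1,\dots,F_j$ of blocks not covering $S$ such that consecutive blocks intersect, $F_1$ meets $A$, and $F_j$ meets $A'$. Its union $F$ is a block, and $F\cap A=F_1\cap A$. The sets $F\cap A$ and $F\cap A'$ are disjoint blocks whose union is a block. By Lemma~\ref{lem:uncross}(ii), they share vertices of total weight $\ell$. These vertices lie in $S$, so they form all of $S$. Hence $F_1$ covers $S$, a contradiction.

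\smallskip\noindent\emph{Algorithm.}
A \emph{sample} is a block $\bl{e,f}$, where $e$ and $f$ are drawn independently from $\mu$. By~\eqref{eq:cut}, it is found by one minimum-cut computation. The \emph{frequency} of an edge is its probability of lying in a sample. Draw $O(\ell\log N)$ samples. Try the edge that occurs most often, and try the base of the first sample as a pin. Repeat until the size bound holds. We show that each trial succeeds with probability at least $1/4$. Put $\theta=1/(4\ell)$.

Suppose that some edge has frequency at least $\theta$. By the Chernoff bound, the edge tried has frequency at least $\theta/2$ with probability at least $1/2$. Every block $F$ avoiding it then has $\mu(F)^2\leq1-\theta/2$, so $\mu(F)\leq1-\theta/4$.

Suppose now that all frequencies are below $\theta$. Given disjoint sets of measure at most $1/2$, the edges $e$ and $f$ lie in the same one with probability at most $1/2$. A common edge of the heavy blocks would therefore have frequency at least $1/2$. So we are in the second case above, and by the same reasoning a sample covers $S$ with probability at least $1/2$. At most $k(S)=\ell$ edges $e'$ have $a(v,e')>0$ for some $v\in S$. With probability at least $1/2-\ell\theta=1/4$, the first sample covers $S$ and contains none of these edges. Its base then equals $k$ on $S$ and zero elsewhere, and the trial succeeds.
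\end{proof}

\subsection{The exchange network}

Let $x$ be tight. Apply Lemma~\ref{lem:centroid} recursively, starting from $E$. This gives a tree of blocks, called \emph{regions}, of depth $O(\ell\log N)$. Each region $W$ has a pin $p_W$, and regions of equal depth are disjoint. The \emph{home} of an edge $e$ is the deepest region containing it. The block $\bl e$ lies in the home of $e$ but in none of its children, so it covers the pin of the home.

The restriction of $x$ to a region $W$ has an orientation for the vertex weights $k-p_W$. This orientation uses all the weight on $V(W)$, so its digraph $D_W$ has no arc leaving $o$, and we delete $o$. The \emph{exchange network} $\net(x)$ consists of disjoint copies of the digraphs $D_W$ and one \emph{terminal} for each $e\in E$. An arc of infinite capacity leads from terminal $e$ to every copy of $e$. Another leads from the copy of $e$ in its home to terminal $e$.

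A vector $z\in\mathbb{R}^E$ is \emph{routable} in a network if some flow has net inflow $z(e)$ at each terminal $e$ and zero at all other nodes.

\begin{proposition}\label{prop:net}
The network $\net(x)$ has $O(\ell m\log N)$ arcs and is constructed by a fast procedure. For some $\Gamma=O(\ell^2\log N)$, the following hold, where $s$ is the slack of $x$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $z$ is routable, then $z(F)\leq\Gamma s(F)$ for every nonempty $F$.
\item If $y$ is tight, then $y-x$ is routable.
\item Terminal $f$ reaches terminal $e$ if and only if $f\in\bl e$.
\end{enumerate}
\end{proposition}

\begin{proof}
The size and time bounds follow from the depth bound.

(i) Let $X$ consist of the terminals in $F$ and, for each region $W$ that is the home of an edge of $F$, the copy of $\widehat{F\cap W}$ in $D_W$. No infinite arc enters $X$. By the equality in~\eqref{eq:cut}, such a region contributes
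\[
s(F\cap W)+\ell-p_W(V(F\cap W))
\]
to the capacity entering $X$. If $F\cap W$ is a block, then it contains $\bl e$ for an edge $e$ with home $W$. It then covers $p_W$, and the contribution is zero. Otherwise, the contribution is at most $(\ell+1)s(F\cap W)$. By Lemma~\ref{lem:uncross}(iv), the regions of one depth contribute at most $(\ell+1)s(F)$ in total.

(ii) Let $z=y-x$, so that $z(E)=0$. Consider a node set $X$ of finite entering capacity. Let $F$ be its set of terminals, and let $F_W$ be the set of edges whose copies in $D_W$ lie in $X$. The infinite arcs force $F=\bigcup_WF_W$. Each nonempty $F_W$ contributes at least $s(F_W)$ to the entering capacity. Merging intersecting sets does not increase the total slack, so $F$ has a partition whose total slack is at most this capacity. Each part $F'$ satisfies $z(F')\leq s(F')$, because $y$ is sparse. Thus $z(F)$ is at most the capacity entering $X$, and the max-flow min-cut theorem applies.

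(iii) If $f\notin\bl e$, then the set $X$ built in (i) for $F=\bl e$ has no entering arc, so $f$ does not reach $e$. Conversely, let $X$ be the set of nodes that reach $e$, and let $W$ be the home of $e$. As in (ii), $F_W$ is a block containing $e$, and its terminals all lie in $X$.
\end{proof}

\begin{corollary}\label{cor:classes}
For tight $x$, a fast procedure lists the classes in an order in which every prefix is a disjoint union of blocks. For sparse $x$, a fast procedure finds all minimal blocks.
\end{corollary}

\begin{proof}
Order the strong components of $\net(x)$ topologically. A prefix containing $e$ contains $\bl e$, so it is the union of its own components. The minimal blocks are the classes reached by no other terminal. If $x$ is not tight, add the dummy edge first.
\end{proof}

\section{Unbiased rounding}\label{sec:round}

From now on, the parameter $\ell$ of the instance is at most $N^{o(1)}$. We construct two procedures.

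The procedure \textsc{Halve} receives a tight integral vector $x$, where $\ell$ and all $k(v)$ are even. Call $e$ \emph{odd} if $x(e)$ is odd. The procedure changes each odd coordinate by $\pm1$ and returns a tight vector with expectation $x$.

The procedure \textsc{Round} receives a tight vector $y\in2^{-j}\Z^E$ with $2^j\leq N^{o(1)}$. For $i=j,\dots,1$, it applies \textsc{Halve} to $2^iy$ with parameters $(2^ik,2^i\ell)$, and replaces $y$ by the result divided by $2^i$. The output is tight and integral, has expectation $y$, and lies between $\lfloor y\rfloor$ and $\lceil y\rceil$. In each call, the odd edges are among the fractional coordinates of the original $y$.

It remains to implement \textsc{Halve}. A \emph{move} replaces $x$ by a tight vector $x+z$, where $z\in\{0,\pm1\}^E$ has expectation zero and is supported on odd edges of one class. Since $z(E)=0$, blocks remain blocks, so a move can only refine the classes.

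\subsection{Small instances and splitting}

\begin{lemma}\label{lem:pair}
Every class contains an even number of odd edges. If $e$ and $f$ are distinct odd edges of one class, then adding $\pm(\one_e-\one_f)$ with a random sign is a move.
\end{lemma}

\begin{proof}
For a block $F$, the value $x(F)=k(V(F))-\ell$ is even. By Corollary~\ref{cor:classes}, the same holds for every prefix of classes, and hence for every class. A set separating $e$ from $f$ has slack at least one.
\end{proof}

Let $W_1,\dots,W_q$ be disjoint blocks. \emph{Splitting} along them produces the restrictions to the sets $W_i$ and one further piece. In that piece, each $W_i$ is replaced by a single edge $V(W_i)$ with the even value $x(W_i)$. In every piece, we merge the vertices of degree one lying in a common edge and add their weights, which changes no slack. Pieces with only one edge are discarded.

\begin{lemma}\label{lem:split}
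The pieces are instances of \textsc{Halve}, and their outputs combine to a valid output for the original instance. After any sequence of splits, the pieces have total size at most $4m$.
\end{lemma}

\begin{proof}
The pieces are tight and have even parameters. In the combined output, each $W_i$ is still a block. Apply Lemma~\ref{lem:uncross}(iv) to a nonempty set $F$ and the blocks $W_i$ meeting it. Each term on the right is the slack of a nonempty set in some piece, so $s(F)\geq0$.

A split preserves the totals of $|E|-1$ and of $\sum_v(\deg v-1)$ over the pieces. A piece with at least two edges has size at most $2(|E|-1)+2\sum_v(\deg v-1)$.
\end{proof}

Splitting makes progress unless one class contains nearly all odd edges. The next three subsections treat this case. Let $r>L^{12}$ be the initial number of odd edges. Let $R$ be the current set of odd edges in the class that has the most, and suppose that $|R|\geq r/2$.

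\subsection{A balanced cut or a well-linked set}

Let $D_0=D-o$, and write $\varrho_0$ for entering capacity in $D_0$. We regard the edge nodes as its terminals. Since $x$ is tight, the arcs leaving $o$ have total capacity $\ell$. Thus~\eqref{eq:cut} gives
\begin{equation}\label{eq:cut0}
s(X\cap E)\leq\varrho_0(X)\qquad\text{and}\qquad\varrho_0(\widehat F)\leq s(F)+\ell .
\end{equation}
Call $U\subseteq R$ \emph{well-linked} if $\min\{|U\cap F|,|U\setminus F|\}\leq Ms(F)$ for every nonempty $F\subseteq E$. The next lemma is a variant of the directed cut-matching game~\cite{louis,bgs}.

\begin{lemma}\label{lem:game}
For some $\beta=1/\log^{O(1)}N$, a fast procedure returns one of the following:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item a set $F\subseteq E$ with $s(F)\leq r/L$ and $|R\cap F|,|R\setminus F|\geq\beta|R|$;
\item a set $U\subseteq R$ with $|U|\geq|R|/2$.
\end{enumerate}
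The probability that it returns a set $U$ that is not well-linked is at most $1/4$.
\end{lemma}

\begin{proof}
Let $J$ and $\tau$ be as in Subroutine~2 and~\ref{f:mix}, taken large enough for all sets of size at most $N$. Put $\beta=1/(40\tau)$, and run \textsc{CutPlayer} on $R$. For each bisection $(A,B)$, compute maximum flows from $A$ to $B$ and from $B$ to $A$ in $D_0$. Here the capacities are multiplied by $L$, and each member of $R$ supplies or absorbs at most one unit.

Suppose that one flow, say the first, has value below $(1/2-\beta)|R|$. The sink side $X$ of a minimum cut satisfies
\[
L\varrho_0(X)+|A\cap X|+|B\setminus X|<(1/2-\beta)|R| .
\]
Then $F=X\cap E$ satisfies (a).

Otherwise, path decompositions give two directed matchings in each round. We call their arcs \emph{real}, and complete each to a perfect matching with at most $\beta|R|$ \emph{fake} arcs. The matching from $A$ to $B$ is given to the cut player. The $2J$ matchings form a digraph on $R$ with all indegrees and outdegrees equal to $J$. Let $U$ consist of the starting points from which the forward and the backward lazy walk of length $\tau$ each use a fake arc with probability at most $0.1$. These probabilities are computed in $O(\tau)$ passes over the digraph. From a uniform start, either walk uses a fake arc with probability at most $\beta\tau=1/40$. Markov's inequality gives $|U|\geq|R|/2$.

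Suppose that the cut player succeeds. The digraph is Eulerian, so~\ref{f:mix} applies to both walks. Let $|F\cap R|\leq|R|/2$. A backward walk from $U\cap F$ ends outside $F$ without using a fake arc with probability at least $0.35$. In that case it traverses a real arc entering $F$. There are at most $2JL\varrho_0(\widehat F)$ such arcs. If one walk starts at each member of $R$, then each arc is traversed $\tau/(2J)$ times in expectation. Hence
\[
0.35\,|U\cap F|\leq\tau L\,(s(F)+\ell).
\]
If $|F\cap R|>|R|/2$, forward walks give the same bound for $|U\setminus F|$. Finally, a set separating $U$ has $s(F)\geq1$, and $3\tau L(\ell+1)\leq M$. So $U$ is well-linked.
\end{proof}

\subsection{The well-linked case}

\begin{lemma}\label{lem:direct}
Given $U\subseteq R$ with $|U|\geq r/4$, a fast procedure either does nothing or performs a move that changes at least $r/L^{11}$ coordinates. If $U$ is well-linked, it performs a move with probability at least $3/4$.
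\end{lemma}

\begin{proof}
We construct a set $T\subseteq U$ of even size, and let $z$ be $1$ on one half of $T$ and $-1$ on the other. We then check that $|T|\geq r/L^{11}$ and that both $x+z$ and $x-z$ are sparse. If so, we choose one of them at random. In the analysis, assume that $U$ is well-linked.

\smallskip\noindent\emph{Two auxiliary matroids.}
Put $q=|U|$ and $h=\lfloor q/(4M)\rfloor$. Call $F\subseteq E$ \emph{small} if $|F\cap U|\leq q/2$, and \emph{large} otherwise. For nonempty $A\subseteq U$, let
\[
g_1(A)=\min\bigl(\{h\}\cup\{s(F):F\text{ small},\ A\subseteq F\}\bigr),\qquad
g_2(A)=\min\bigl(\{h\}\cup\{s(F):F\text{ large},\ A\cap F=\emptyset\}\bigr).
\]
Both functions are nondecreasing, and well-linkedness gives $g_i(A)\geq|A|/(8M)$. A small set of slack below $h$ contains fewer than $q/4$ members of $U$, so the union of two such sets is small. Likewise, the intersection of two large sets of slack below $h$ is large. Hence the submodular inequality for an intersecting pair follows from that of $s$ if both values are below $h$, and from monotonicity otherwise.

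By~\ref{f:matroid}, each $g_i$ defines a matroid $\mathcal K_i$ on $U$ in which every set $A$ has rank at least $|A|/(8M)$. If $T$ is independent in both, then $x\pm z$ are sparse. Indeed, $|z(F)|\leq|T\cap F|\leq s(F)$ for small nonempty $F$, and $|z(F)|\leq|T\setminus F|\leq s(F)$ for large $F$.

Choose a uniform subset $T_0\subseteq U$ of size $t=\lfloor q/M^5\rfloor$. Let $T_i^*$ be a basis of $T_0$ in $\mathcal K_i$, and let $\nu_i=t-|T^*_i|$ be its nullity. A set of size at most $t$ spans at most $8Mt$ elements. Drawing $T_0$ one element at a time thus gives
\[
\Ex\nu_i\leq 8Mt^2/(q-t)\leq16t/M^4 .
\]
The algorithm does not compute $T_i^*$. It prunes $T_0$ to satisfy two relaxed conditions instead.

\smallskip\noindent\emph{First pruning.}
We find $T_1\subseteq T_0$ with
\begin{equation}\label{eq:p1}
|T_1\cap F|\leq s(F)+|U\cap F|/M^2\qquad\text{for all nonempty }F.
\end{equation}
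For $A\subseteq T_0$, put $x_A=M^2x+M^2\one_A-\one_U$, which is nonnegative. Condition~\eqref{eq:p1} says that $x_{T_1}$ is $(M^2k,M^2\ell)$-sparse. The set $T_1^*$ satisfies it: for small $F$ by independence, and for large $F$ because $q/2\geq M^2t$.

In the digraph of an orientation of $x_\emptyset$ with weights $M^2k$, send a maximum flow from $o$ to $T_0$, with at most $M^2$ units to each member. Its value is at least $M^2|T_1^*|$, so at most $M^2\nu_1$ members are unsaturated. Let $A$ be the set of saturated members. Then $x_A$ is $(M^2k,0)$-sparse.

For $j=0,\dots,M^2\ell-1$, find the minimal blocks of $x_A$ for the parameters $(M^2k,j)$ by Corollary~\ref{cor:classes}. They are disjoint. Each contains a member of $A\setminus T_1^*$, because $T_1^*$ satisfies~\eqref{eq:p1}. So there are at most $\nu_1$ of them. Delete from $A$ one member in each, after which $x_A$ is $(M^2k,j+1)$-sparse. The final set is $T_1$, and $|T_0\setminus T_1|\leq M^2(\ell+1)\nu_1\leq M^3\nu_1$.

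\smallskip\noindent\emph{Second pruning.}
We find $T_2\subseteq T_0$ with
\begin{equation}\label{eq:p2}
|T_2\setminus F|\leq s(F)+|U\setminus F|/M^2\qquad\text{for all }F\subseteq E.
\end{equation}
Both $\emptyset$ and $T_2^*$ satisfy this: for large $F$ by independence, and for small $F$ because $q/2\geq M^2(t+\ell)$. Multiply the capacities of $D$ by $M^2$. Add an arc of capacity $M^2$ from $o$ to each member of $T_0$, and a unit arc from each member of $U$ to a new sink. By~\eqref{eq:cut} and the max-flow min-cut theorem, \eqref{eq:p2} holds exactly when some flow saturates all arcs from $o$ to $V\cup T_2$.

First saturate the arcs from $o$ to $V$. Then augment to a maximum flow without decreasing the flow on any arc leaving $o$. Let $T_2$ be the set of members of $T_0$ whose arcs are saturated. The flow has value at least $M^2(\ell+|T_2^*|)$, so $|T_0\setminus T_2|\leq M^2\nu_2$.

\smallskip\noindent\emph{Removing the remaining circuits.}
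Let $T'=T_1\cap T_2$. By Markov's inequality, $|T'|\geq t/2$ with probability at least $1-64/M$. By~\eqref{eq:p1}, \eqref{eq:p2}, well-linkedness and $t\leq h$, every nonempty $A\subseteq T'$ satisfies $|A|\leq(1+1/M)g_i(A)$. By the rank formula, $A$ has nullity at most $|A|/M$ in $\mathcal K_i$.

We now delete random elements of $T'$ one at a time, as in matroid sampling~\cite{karger}. If the current set has nullity $\nu$, then so does the union of its circuits. This union therefore has at least $M\nu$ elements, and deleting any of them lowers the nullity. So a deletion lowers the nullity with probability at least $M\nu/|T'|$. After $\lceil|T'|/2\rceil$ deletions, the expected nullity in each matroid is at most $te^{-M/2}$. Let $T$ be the remaining set, less one element if needed for parity. With probability at least $3/4$, it is independent in both matroids and has at least $t/4-2\geq r/L^{11}$ elements.

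Whether or not $U$ is well-linked, the construction consists of $L^{O(1)}$ fast calls.
\end{proof}

\subsection{The case of a balanced cut}

Put
\[
\Lambda=2^{\sqrt{\log N}},\qquad\beta_i=8^{-i}\beta/2,\qquad\gamma=8^{-\sqrt{\log N}}\beta/8 .
\]
Both $\Lambda$ and $1/\gamma$ are $N^{o(1)}$. The instance is \emph{dispersed} if no class has more than $(1-\gamma)r$ odd edges. Given a balanced cut of small slack, we let its slack perform a random walk with large steps.

\begin{lemma}\label{lem:tighten}
Suppose that \textsc{Round} is available for vectors with at most $6r/L$ fractional coordinates. Given a set as in Lemma~\ref{lem:game}(a), one can perform a sequence of moves that disperses the instance with probability at least $1/(2\Lambda)$. The expected number of fast calls and calls to \textsc{Round} is $N^{o(1)}$.
\end{lemma}

\begin{proof}
We recompute $D_0$ and $R$ after every move, and stop as soon as the instance is dispersed. Until then, $R$ only shrinks, and it loses at most $\gamma r$ edges in total.

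We work in stages $i=0,1,\dots$. Stage $i$ starts with a set $F$ of slack $s_i\leq r/(L\Lambda^i)$ that has at least $\beta_ir$ edges of $R$ on each side. The given set starts stage $0$. Since $F$ separates a class, $s_i\geq1$. Hence only stages $i\leq\sqrt{\log N}$ can occur. The stage \emph{fails}, and the procedure stops, if $s(F)$ reaches $2s_i$.

In one step of the stage, let $B=R\cap F$ and $A=R\setminus F$. Consider the vectors $z$ with entries in $\{0,1\}$ on $B$, in $\{0,-1\}$ on $A$, and zero elsewhere, such that both $z$ and $-z$ are routable in $D_0$. Find one that maximizes $t=z(B)$. This is a minimum-cost circulation on two copies of $D_0$. Each member of $B$ has a unit arc of cost $-1$ from the first copy to the second, and each member of $A$ has a unit arc back. By~\eqref{eq:cut0},
\[
t\leq s(F)+\ell<2s_i+\ell\leq3r/L .
\]

\smallskip\noindent\emph{Case 1: $t\leq s_i/\Lambda$.}
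We start the next stage. Let $A_0\subseteq A$ and $B_0\subseteq B$ be the edges on which $z$ vanishes. Each of these sets has at least $(\beta_i-\gamma)r-t\geq\beta_ir/2$ members. Consider the residual digraphs of the flows routing $z$ and $-z$. Since $t$ is maximum, no member of $A_0$ is strongly connected to a member of $B_0$ in both. So in one of the two digraphs, no strong component contains both more than half of $A_0$ and more than half of $B_0$. Every strong component of that digraph misses at least $\beta_ir/4$ edges of $R$.

Order its strong components topologically, and let $X$ be the shortest prefix containing at least $\beta_ir/8$ edges of $R$. At least $\beta_ir/8$ edges of $R$ lie outside $X$. No residual arc enters $X$, so $\varrho_0(X)$ equals the net inflow of $X$, which is at most $t$. By~\eqref{eq:cut0}, the set $X\cap E$ can start stage $i+1$.

\smallskip\noindent\emph{Case 2: $t>s_i/\Lambda$.}
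Let $\alpha$ be the power of two with $\ell<\alpha\leq2\ell$. Both vectors $x\pm z/\alpha$ are tight. Indeed, $z(F')=0$ for every block $F'$, and $|z(F')|\leq s(F')+\ell\leq\alpha s(F')$ for every other nonempty $F'$. Choose the sign at random and apply \textsc{Round}. There are $2t\leq6r/L$ fractional coordinates, and the resulting change of $x$ is a move.

\smallskip
Within a stage, $s(F)$ is a nonnegative martingale starting at $s_i$. So the stage fails with probability at most $1/2$. Given the sign, a step has mean $\mp t/\alpha$, so its second moment is at least $(s_i/(\Lambda\alpha))^2$. A step changes $s(F)$ by at most $t$, so $s(F)\leq(4+\ell)s_i$ throughout. By optional stopping, the expected number of moves in the stage is at most $((4+\ell)\Lambda\alpha)^2=N^{o(1)}$. With probability at least $2^{-\sqrt{\log N}-1}$ no stage fails, and then the instance is dispersed.
\end{proof}

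\subsection{The rounding algorithm}

\begin{algorithm}[H]
\caption{\textsc{Halve}$(x)$}\label{alg:halve}
\begin{algorithmic}[1]
\State $r\gets$ the number of odd edges
\If{$r\leq L^{12}$}
\State apply the moves of Lemma~\ref{lem:pair} until no edge is odd, and \Return $x$
\EndIf
\While{some class has more than $(1-\gamma)r$ odd edges}
\State run the procedure of Lemma~\ref{lem:game}
\State in case (a) apply Lemma~\ref{lem:tighten}, and in case (b) apply Lemma~\ref{lem:direct}
\EndWhile
\If{at least $\gamma r/4$ odd edges remain}
\State split along the components of the shortest prefix of classes with at least $\gamma r/4$ odd edges
\EndIf
\State apply \textsc{Halve} to each piece, or to the unsplit instance, and \Return the combined vector\label{line:pieces}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:round}
For $\ell\leq N^{o(1)}$, the procedures \textsc{Halve} and \textsc{Round} are correct and fast.
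\end{theorem}

\begin{proof}
We use induction on $r$. The case $r\leq L^{12}$ takes $L^{O(1)}$ fast calls.

With probability at least $1/2$, an iteration of the loop either applies Lemma~\ref{lem:tighten} or performs a move of Lemma~\ref{lem:direct}. The first event occurs at most $2\Lambda$ times in expectation, and the second at most $L^{11}$ times. In expectation, the loop thus makes $L^{O(1)}$ fast calls. It also makes $N^{o(1)}$ \emph{inner} calls to \textsc{Halve} through \textsc{Round}, each with at most $6r/L$ odd edges.

The chosen prefix has between $\gamma r/4$ and $(1-3\gamma/4)r$ odd edges. So every instance in line~\ref{line:pieces} has at most $(1-\gamma/4)r$ odd edges. The moves form a bounded martingale that stops almost surely, so they preserve the expectation. Correctness follows from Lemma~\ref{lem:split}.

The recursion in line~\ref{line:pieces} has $O(\gamma^{-1}\log N)=N^{o(1)}$ generations, each of total size at most $4m$. Let $\phi(r)$ bound the expected time per unit of size for instances with at most $r$ odd edges. Then
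\[
\phi(r)\leq N^{O(\sqrt\varepsilon)}+N^{o(1)}\,\phi(6r/L).
\]
Inner calls are nested to depth at most $2/\varepsilon$, a constant. Each level multiplies the size by at most $4$, replaces $\ell$ by at most $2\ell^2$, and multiplies the total vertex weight by at most $2\ell$. Thus $\ell$ stays $N^{o(1)}$ and the weights stay polynomial. It follows that $\phi(r)\leq N^{O(\sqrt\varepsilon)}$.
\end{proof}

\section{Optimization algorithms}\label{sec:main}

\subsection{Weighted intersection}

We identify subsets of $E$ with their incidence vectors. Add a dummy edge to each of the two hypergraphs. In either hypergraph, we extend $y\in\mathbb{R}^E$ by the dummy value $k(V)-\ell-y(E)$. If $y$ is sparse, its extension is tight.

\begin{lemma}\label{lem:relax}
Let $x_i\in\{0,1\}^E$ be sparse in the $i$th hypergraph, for $i=1,2$. One minimum-cost flow computation finds a vector $y\in\{0,1\}^E$ of maximum weight such that $y-x_i$ is routable in $\net(x_i)$ for both $i$.
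\end{lemma}

\begin{proof}
Take $\net(x_1)$ and the reverse of $\net(x_2)$, with zero costs. For each $e\in E$, add a unit arc of cost $-w(e)$ from the first terminal $e$ to the second; its flow is $y(e)$. Add an infinite arc from the second dummy terminal to the first. The first terminal $e$ has supply $x_1(e)$, and the second has demand $x_2(e)$. The first dummy terminal has demand $x_1(E)$, and the second has supply $x_2(E)$. Flow conservation then expresses exactly the two routability conditions.
\end{proof}

Let $\alpha$ be the least power of two that is at least the value $\Gamma$ of Proposition~\ref{prop:net} for both hypergraphs. Let $\Theta$ be a large polynomial in $N$.

\begin{algorithm}[H]
\caption{Weighted intersection of two count matroids}\label{alg:main}
\begin{algorithmic}[1]
\State replace each $w(e)$ by $(\Theta|E|+1)w(e)$ plus a uniform element of $\{1,\dots,\Theta\}$
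\State $x_1\gets0$, $x_2\gets0$
\For{$O(\alpha\log N)$ iterations}
\State construct $\net(x_1)$ and $\net(x_2)$, and compute $y$ by Lemma~\ref{lem:relax}
\State $x_i\gets\textsc{Round}\bigl(x_i+(y-x_i)/\alpha\bigr)$ in the $i$th hypergraph, for $i=1,2$
\EndFor
\State \Return the last vector $y$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let two count matroids on $E$ be given by hypergraphs of total size $N$, with polynomially bounded vertex weights and with parameters $\ell_1,\ell_2\leq N^{o(1)}$. Let $w\in\Z^E$ be polynomially bounded. A maximum-weight common independent set can be found with high probability in expected time $N^{1+o(1)}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:net}(i), the vector $x_i+(y-x_i)/\alpha\in[0,1]^E$ is sparse, so its extension is tight. Hence the calls to \textsc{Round} are valid, and $x_i$ is always independent in the $i$th matroid. Algorithm~\ref{alg:main} makes $N^{o(1)}$ fast calls. Its expected running time is $N^{1+O(\sqrt\varepsilon)}$, where $\varepsilon>0$ is arbitrary.

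From now on, $w$ denotes the perturbed weights. Every optimum for $w$ is optimal for the original weights. By~\ref{f:iso}, we may assume that there is a unique optimum $y^*$. Put $w'=w+(\one-2y^*)/|E|$. For every $y\in\{0,1\}^E$,
\begin{equation}\label{eq:gap}
w'\cdot(y^*-y)=w\cdot(y^*-y)-\|y-y^*\|_1/|E| .
\end{equation}
Since $w$ is integral, $y^*$ is also optimal for $w'$. Write $w'=w_1+w_2$ as in~\ref{f:split}, and define
\[
\Phi=w_1\cdot(y^*-x_1)+w_2\cdot(y^*-x_2).
\]
Then $\Phi\geq0$ at all times, and initially $\Phi_0=w'\cdot y^*\leq N^{O(1)}$.

By Proposition~\ref{prop:net}(ii), $y^*$ is a candidate in Lemma~\ref{lem:relax}. So the computed vector $y$ satisfies $w\cdot y\geq w\cdot y^*$. The rounding is unbiased. Given the current state, the next value $\Phi'$ therefore satisfies, by~\eqref{eq:gap},
\[
0\leq\Ex\Phi'=\Bigl(1-\frac1\alpha\Bigr)\Phi+\frac{w'\cdot(y^*-y)}{\alpha}
\leq\Bigl(1-\frac1\alpha\Bigr)\Phi-\frac{\|y-y^*\|_1}{\alpha|E|}.
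\]
Thus $\Ex\Phi\leq(1-1/\alpha)^j\Phi_0$ after $j$ iterations. In the next iteration,
\[
\Pr[y\neq y^*]\leq\Ex\|y-y^*\|_1\leq\alpha|E|(1-1/\alpha)^j\Phi_0 .
\]
For a suitable $j=O(\alpha\log N)$, this is below any prescribed inverse polynomial in $N$.
\end{proof}

\begin{note}\label{note:bases}
Let the costs be nonnegative integers, and give each element the weight $C$ minus its cost, where $C$ exceeds the total cost. Theorem~\ref{thm:main} then finds a cheapest common independent set among those of maximum size.
\end{note}

\subsection{Applications}

All algorithms below succeed with high probability, their running times are expected, and costs are polynomially bounded nonnegative integers.

\begin{corollary}
For $\ell\leq m^{o(1)}$ and arbitrary real edge weights, a maximum-weight $(k,\ell)$-sparse set in a hypergraph of size $m$ can be found in $m^{1+o(1)}$ time.
\end{corollary}

\begin{proof}
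Delete the edges of nonpositive weight. By the greedy algorithm, the other weights may be replaced by their ranks in sorted order. Intersect the matroid with itself.
\end{proof}

\begin{corollary}
Fix $\kappa$ and $\kappa'$. In a graph with $m$ edges, a cheapest packing of $\kappa$ spanning subgraphs that are rigid in the plane and $\kappa'$ spanning trees, all edge-disjoint, can be found in $m^{1+o(1)}$ time if one exists.
\end{corollary}

\begin{proof}
Take $\kappa$ copies of the graph with the $(2,3)$-count and $\kappa'$ copies with the $(1,1)$-count. Raise $\ell$ to $3$ in the latter by Note~\ref{note:wlog}. The disjoint union of hypergraphs with the same $\ell$ represents the direct sum of their matroids. Intersect it with the partition matroid that allows one copy of each edge, and use Note~\ref{note:bases}.
\end{proof}

The same proof computes the union of any fixed number of count matroids, together with the partition into independent sets.

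\begin{corollary}
Let $G$ be a digraph with $m$ arcs, arc costs, and a root, and let $1\leq\kappa\leq m^{o(1)}$. A cheapest subgraph with $\kappa$ internally disjoint paths from the root to every other vertex can be found in $m^{1+o(1)}$ time if one exists.
\end{corollary}

\begin{proof}
We write Frank's reduction~\cite{frank2009} in our terms. In an inclusion-wise minimal solution, no arc enters the root and every other vertex has indegree exactly $\kappa$~\cite{frank2009}. Delete the loops and the arcs entering the root. The first matroid is the partition matroid that allows $\kappa$ arcs into each vertex.

For the second, give each arc leaving the root its own new tail, of weight $1$. Each non-root vertex $v$ gets weight $1$ and a companion $v'$ of weight $\kappa-1$, omitted if $\kappa=1$. An arc $uv$ becomes the edge $\{u,v,v'\}$, and $\ell=\kappa$. Let a set $F$ of arcs have head set $X$, and let $Y$ be the set of its tails outside $X$. Then $k(V(F))=\kappa|X|+|Y|$.

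Let $I$ have indegree $\kappa$ at every non-root vertex. By Menger's theorem, $I$ is infeasible exactly when some nonempty set $X$ of non-root vertices has fewer than $\kappa$ in-neighbours outside $X$, counting the new tails. In that case, the $\kappa|X|$ arcs of $I$ with head in $X$ violate sparsity.

Conversely, suppose that a nonempty $F\subseteq I$ has $|F|>\kappa|X|+|Y|-\kappa$. Then fewer than $\kappa-|Y|$ other arcs of $I$ have their head in $X$. So $X$ has fewer than $\kappa$ in-neighbours outside $X$. Thus $I$ is feasible if and only if it is sparse, and Note~\ref{note:bases} applies.
\end{proof}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{as} A.~Ageev and M.~Sviridenko. Pipage rounding: a new method of constructing algorithms with proven performance guarantee. \emph{J. Comb. Optim.} 8, 2004.
\bibitem{ak} P.~Arkhipov and V.~Kolmogorov. Faster algorithms for packing forests in graphs and related problems. arXiv:2409.20314.
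\bibitem{bgs} A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak. Deterministic decremental reachability, SCC, and shortest paths via directed expanders and congestion balancing. \emph{FOCS}, 2020.
\bibitem{brand} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. \emph{FOCS}, 2023.
\bibitem{ccpv} G.~Calinescu, C.~Chekuri, M.~P\'al, and J.~Vondr\'ak. Maximizing a monotone submodular function subject to a matroid constraint. \emph{SIAM J. Comput.} 40, 2011.
\bibitem{cs} K.~Chandrasekaran and H.~Sagar. Canonical cut hierarchy in almost-linear time via reduction to max-flow. arXiv:2611.08466.
\bibitem{chechik} S.~Chechik, T.~D. Hansen, G.~F. Italiano, V.~Loitzenbauer, and N.~Parotsidis. Faster algorithms for computing maximal 2-connected subgraphs in sparse directed graphs. \emph{SODA}, 2017.
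\bibitem{dm} B.~De\'ak and P.~Madarasi. Asymptotically faster algorithms for recognizing $(k,\ell)$-sparse graphs. arXiv:2604.13025.
\bibitem{dmweighted} B.~De\'ak and P.~Madarasi. Quadratic-time algorithm for the maximum-weight $(k,\ell)$-sparse subgraph problem. arXiv:2511.20882.
\bibitem{edmonds} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and their Applications}, 1970.
\bibitem{flsw} H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898.
\bibitem{forster} S.~Forster, D.~Nanongkai, T.~Saranurak, L.~Yang, and S.~Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. \emph{SODA}, 2020.
\bibitem{frank1981} A.~Frank. A weighted matroid intersection algorithm. \emph{J. Algorithms} 2, 1981.
\bibitem{frank2009} A.~Frank. Rooted $k$-connections in digraphs. \emph{Discrete Appl. Math.} 157, 2009.
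\bibitem{frankbook} A.~Frank. \emph{Connections in Combinatorial Optimization}. Oxford University Press, 2011.
\bibitem{ft} A.~Frank and \'E.~Tardos. An application of submodular flows. \emph{Linear Algebra Appl.} 114/115, 1989.
\bibitem{gabow1993} H.~N. Gabow. A representation for crossing set families with applications to submodular flow problems. \emph{SODA}, 1993.
\bibitem{gw} H.~N. Gabow and H.~H. Westermann. Forests, frames, and games: algorithms for matroid sums and applications. \emph{Algorithmica} 7, 1992.
\bibitem{gabowxu} H.~N. Gabow and Y.~Xu. Efficient theoretic and practical algorithms for linear matroid intersection problems. \emph{J. Comput. Syst. Sci.} 53, 1996.
\bibitem{karger} D.~R. Karger. Random sampling and greedy sparsification for matroid optimization problems. \emph{Math. Program.} 82, 1998.
\bibitem{krv} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM} 56, 2009.
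\bibitem{kr} S.~Khuller and B.~Raghavachari. Improved approximation algorithms for uniform connectivity problems. \emph{J. Algorithms} 21, 1996.
\bibitem{laman} G.~Laman. On graphs and rigidity of plane skeletal structures. \emph{J. Eng. Math.} 4, 1970.
\bibitem{leestreinu} A.~Lee and I.~Streinu. Pebble game algorithms and sparse graphs. \emph{Discrete Math.} 308, 2008.
\bibitem{lorea} M.~Lorea. On matroidal families. \emph{Discrete Math.} 28, 1979.
\bibitem{louis} A.~Louis. Cut-matching games on directed graphs. arXiv:1010.1047.
\bibitem{mihail} M.~Mihail. Conductance and convergence of Markov chains: a combinatorial treatment of expanders. \emph{FOCS}, 1989.
\bibitem{mvv} K.~Mulmuley, U.~Vazirani, and V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem{st} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.} 26, 1983.
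\bibitem{streinutheran} I.~Streinu and L.~Theran. Sparse hypergraphs and pebble game algorithms. \emph{European J. Combin.} 30, 2009.
\bibitem{tanigawa} S.~Tanigawa. Generic rigidity matroids with Dilworth truncations. \emph{SIAM J. Discrete Math.} 26, 2012.
\bibitem{tz} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM} 52, 2005.
\bibitem{whiteley} W.~Whiteley. A matroid on hypergraphs, with applications in scene analysis and geometry. \emph{Discrete Comput. Geom.} 4, 1989.
\bibitem{zhou} Z.~Zhou. Minimum-cost $k$-arborescence packing in $\widetilde O(km+k^4n)$ time. arXiv:2611.08256.
\end{thebibliography}

\end{document}
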